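# Period Matrices of Smooth and Singular Projective Hypersurfaces in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that the period integrals of every projective hypersurface, smooth or not, can be obtained from those of the Fermat hypersurface in polynomial time. Let $X_G\subset\mathbf P^n$ be defined by a form $G$ of degree $d$ with $h$-bit integer coefficients. We compute, to $p$ bits, the periods of a spanning set of rational $n$-forms over a $\mathbb Z$-basis of $H_n(\mathbf P^n-X_G,\mathbb Z)$. The algorithm is deterministic and uses $(d^nh)^{O(1)}p(\log p)^{O(1)}$ bit operations. We also compute in polynomial time the integral monodromy of any pencil of hypersurfaces, even if all its members are singular.

## 1. Introduction

Park and Park [PP] expressed the period matrix of a formal deformation of a Calabi–Yau hypersurface as an algebraically computable series times the period matrix of the original hypersurface. They expected their methods to extend well beyond smooth hypersurfaces. We take up the computational problem behind their formula: to reach an actual hypersurface, with arbitrary singularities, and to bound the cost.

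### 1.1 The main theorems

Fix $n\ge2$ and $d\ge3$. Let $S=\mathbb C[x_0,\dots,x_n]$, and let $B=x_0^d+\dots+x_n^d$ be the Fermat form. For $0\ne G\in S_d$ put $U_G=\mathbf P^n-X_G$. This variety is smooth and affine, so $H_n(U_G,\mathbb Z)$ is free. Let
$$\Omega=\sum_i(-1)^ix_i\,dx_0\wedge\cdots\wedge\widehat{dx_i}\wedge\cdots\wedge dx_n .$$
Fix a pole order $k\ge n$. The *period vector* of $\gamma\in H_n(U_G,\mathbb C)$ is
$$y_G(\gamma)=\Big(\int_\gamma\frac{x^a\,\Omega}{G^k}\Big)_{|a|=kd-n-1}.$$
These forms span $H^n(U_G,\mathbb C)$, by Griffiths [Gr] if $X_G$ is smooth and by Deligne and Dimca [DD] in general. We measure size by
$$R=\binom{(k+1)d}{n}.$$
Always $R\ge d^n$, and $R\le d^{3n}$ when $k=n$.

**Theorem 1.1.** *There are an absolute constant $c$ and a deterministic algorithm as follows. The input is a nonzero $G\in S_d$ with integer coefficients of absolute value less than $2^h$, together with integers $k\ge n$ and $p\ge2$. In at most*
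$$(R+h)^c\,p\,(\log_2p)^c$$
*bit operations, the algorithm returns:*

*(a) the rank $\beta$ of $H_n(U_G,\mathbb Z)$;*

*(b) the vectors $y_G(\gamma_1),\dots,y_G(\gamma_\beta)$ with error at most $2^{-p}$, where $\gamma_1,\dots,\gamma_\beta$ is a $\mathbb Z$-basis of $H_n(U_G,\mathbb Z)$ independent of $p$.*

*These vectors have length at most $2^{(R+h)^c}$.*

The form $G$ may be reducible or non-reduced. When $X_G$ is smooth, the rank is
$$b=\frac{(d-1)^{n+1}+(-1)^{n+1}(d-1)}{d},$$
so the size of the output forces a factor $d^{\Omega(n)}$ in the running time.

Let $\mathcal U\subset S_d$ be the set of forms defining smooth hypersurfaces. Let $\mathbb V$ be the local system on $\mathcal U$ with fibres $H_n(U_{G'},\mathbb Z)$. A compact cycle in $U_G$ also lies in $U_{G'}$ for all $G'$ near $G$, so it defines a section of $\mathbb V$ there. The singular case rests on the converse.

**Theorem 1.2.** *For every $0\neq G\in S_d$ and every sufficiently small ball $\mathcal B$ centred at $G$, this construction is an isomorphism*
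$$H_n(U_G,\mathbb Z)\xrightarrow{\ \sim\ }\Gamma(\mathcal B\cap\mathcal U,\mathbb V).$$

For complex coefficients and $d=n+1$, this is close to the description of the solutions of the tautological system by Bloch, Huang, Lian, Srinivas and Yau [BHLSY]. We need the integral statement in every degree, and we prove it directly.

### 1.2 Applications

For smooth $X_G$, the pole order filtration is the Hodge filtration. Theorem 1.1 therefore computes the Hodge structure on the primitive cohomology in time polynomial in its rank, the height and the precision.

The method also applies to families whose general member is singular, such as those arising from diagonals and constant terms.

**Theorem 1.3.** *Let $G,H\in S_d$ be linearly independent, with integer coefficients of absolute value less than $2^h$. In $(d^nh)^{O(1)}$ bit operations one can compute:*

*(a) a nonzero polynomial of degree at most $(n+1)(d-1)^n$, off whose zero set $Z$ the groups $H_n(U_{G+sH},\mathbb Z)$ form a local system;*

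*(b) the exact integer monodromy matrices of this local system along a set of loops generating $\pi_1(\mathbb C-Z)$.*

Our results concern the middle homology of hypersurface complements. They do not cover all cohomological degrees of arbitrary varieties, and they do not decide exact relations between periods. Cycles are specified as integer combinations of transported Fermat cycles, not as triangulated chains. We have not optimized $c$.

### 1.3 The approach and earlier work

The idea of computing periods by numerical continuation from a Fermat hypersurface is due to Sertöz [Se]. Lairez, Pichon-Pharabod and Vanhove [LPV] gave another algorithm for smooth hypersurfaces, based on Lefschetz pencils and numerically recovered monodromy. Its cost is quasi-linear in the precision for a *fixed* hypersurface. The same holds for the volume of a fixed semi-algebraic set [LMS]. This quasi-linear behaviour comes from binary splitting [CC, vdH], which we also use.

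Bounds polynomial in $d^n$ are known for finding Picard–Fuchs equations [BLS], and for Lauder's $p$-adic deformation method [La]. We know of no earlier bound for complex period matrices that is polynomial in $d^n$, $h$ and $p$ together, even in the smooth case.

There are two difficulties.

First, a small differential equation need not have small solutions. The Gauss–Manin matrix has entries with polynomially many *digits*. Gronwall's inequality then allows its solutions, and the rounding errors, to have exponentially many digits. We measure cycles in the Hodge norm instead. By the Schwarz lemma, its logarithm changes by a polynomial amount along suitable paths; Deligne [De] used this principle to bound monodromy. We then compare the Hodge norm effectively with the length of the period vector.

Second, at a singular hypersurface some cycles disappear, and one must determine exactly which survive. Theorem 1.2 turns this into a question about monodromy on one explicit nearby line. That question is answered by integer linear algebra, without resolving singularities or triangulating.

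### 1.4 Plan of the paper

Section 2 proves the estimates on the Hodge norm. Section 3 uses them to transport period vectors from the Fermat hypersurface. Section 4 treats singular hypersurfaces and proves the three theorems.

## 2. Period vectors and the Hodge norm

Throughout, $L\ge R$ is a size parameter. The letter $\Lambda$ denotes a quantity $2^{L^c}$, where $c$ is an absolute constant that may change between occurrences. An object over $\mathbb Q(i)$ has *size at most $L$* if the numerators and denominators of its coefficients have at most $L$ bits.

We use the standard polynomial bounds for exact linear algebra, Hermite normal forms, root separation and root approximation [BPR, KB].

### 2.1 Classical facts

For any $G\ne0$, every regular $n$-form on $U_G$ can be written $P\Omega/G^j$. The exact forms are spanned by
$$\frac{jA\,\partial_iG}{G^{j+1}}\,\Omega-\frac{\partial_iA}{G^j}\,\Omega,\qquad j\ge1,\quad A\in S_{jd-n}; \tag{2.1}$$
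see [Gr, (4.4), (4.5)]. The quotient is $H^n(U_G,\mathbb C)$ by Grothendieck's comparison theorem [Gro].

For $G\in\mathcal U$, with Jacobian ideal $J$, we use the following results.

**(G1)** [Gr, §4] The map $S_{kd-n-1}\to H^n(U_G,\mathbb C)$ is onto. Its kernel is spanned by the polynomials $(k-1)A\,\partial_iG-G\,\partial_iA$. Hence $y_G$ is injective, and its image $E_G$ is the annihilator of these polynomials.

**(G2)** [Gr, §§3, 8] The tube map $H_{n-1}(X_G,\mathbb Z)\to H_n(U_G,\mathbb Z)$ is onto. It identifies $H_n(U_G,\mathbb Q)$ with the primitive homology of $X_G$. Let $P$ run through bases of $(S/J)_{jd-n-1}$ for $1\le j\le n$. Then the classes $\operatorname{Res}(P\Omega/G^j)$ form a basis of the primitive cohomology, adapted to the Hodge filtration.

**(G3)** [CG] The ring $S/J$ is Gorenstein with socle degree $(n+1)(d-2)$. Let $\operatorname{res}$ be the functional on the socle with $\operatorname{res}(\operatorname{Hess}G)=(d-1)^{n+1}$. The cup product of $\operatorname{Res}(P\Omega/G^j)$ and $\operatorname{Res}(P'\Omega/G^{j'})$ vanishes if $j+j'\le n$. If $j+j'=n+1$, it equals
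$$\pm\frac{(2\pi i)^{n-1}d}{(j-1)!\,(j'-1)!}\operatorname{res}(PP').$$

Let $\operatorname{Disc}(G)$ be the resultant of the partial derivatives of $G$. It is a homogeneous integer polynomial of degree
$$D=(n+1)(d-1)^n$$
in the coefficients of $G$. It vanishes exactly off $\mathcal U$. Its zero set is irreducible, and a general point of that set defines a hypersurface with a single node.

Macaulay's formula writes $\operatorname{Disc}$ as a quotient of two determinants of order at most $R$, with entries linear in $G$. Both matrices equal $d$ times the identity at $B$. Thus $\operatorname{Disc}(G+tB)$ is a quotient of characteristic polynomials, and is computable in polynomial time [Ca]. By interpolation, so is the restriction of $\operatorname{Disc}$ to any line or plane. Since $\operatorname{Disc}$ divides the first determinant, Mahler's bound for factors shows that the absolute values of its coefficients sum to at most $2^{R^{O(1)}}$.

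### 2.2 Growth of the Hodge norm

By (G2), $\mathbb V$ underlies a polarized variation of Hodge structure of rank $b$. Write $\|\gamma\|_G$ for its Hodge norm. It is dual to the $L^2$-norm of primitive harmonic $(n-1)$-forms on $X_G$ for the Fubini–Study metric.

**Proposition 2.1.** *Suppose that $G+tH\in\mathcal U$ for $|t|<\varrho$, and let $\gamma_t\ne0$ be a flat section of $\mathbb V_{\mathbb C}$. At $t=0$, the gradient of $\log\|\gamma_t\|$ has length at most $3n\sqrt b/\varrho$.*

*Proof.* Let $\theta$ be the Higgs field evaluated on $\partial_t$, and use Hilbert–Schmidt norms. The flat connection is the sum of a unitary connection and $\theta\,dt+\theta^*d\bar t$. So the gradient has length at most $2\|\theta\|$.

Where $\theta\ne0$, the curvature formula for Hodge bundles gives
$$\partial_t\partial_{\bar t}\log\|\theta\|^2\ \ge\ \frac{\|[\theta^*,\theta]\|^2}{\|\theta\|^2};$$
see [GS] or [Si, §10]. Let $Y$ act on each Hodge component by its first Hodge index. Then $[\theta,Y]=\theta$ and $\|Y\|^2\le n^2b$. Hence
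$$\|\theta\|^2=\operatorname{tr}\big(Y[\theta^*,\theta]\big)\le n\sqrt b\,\|[\theta^*,\theta]\|.$$
Thus $u=\|\theta\|^2$ satisfies $\partial_t\partial_{\bar t}\log u\ge u/(n^2b)$. The Ahlfors–Schwarz lemma gives $u(0)\le2n^2b/\varrho^2$. ∎

### 2.3 Comparison with period vectors

**Proposition 2.2.** *Let $G\in\mathcal U$ and $\gamma\in H_n(U_G,\mathbb C)$.*

*(a) If the coefficients of $G$ have absolute value at most $2^L$ and $|\operatorname{Disc}(G)|\ge2^{-L}$, then $|y_G(\gamma)|\le\Lambda\|\gamma\|_G$.*

*(b) If $G$ is defined over $\mathbb Q(i)$ and has size at most $L$, then $\|\gamma\|_G\le\Lambda|y_G(\gamma)|$.*

*Proof.* (a) We first bound the gradient of $G$ from below. Let $x$ be a unit vector. Put $g=\nabla G(x)$ and $\ell(z)=\sum\bar x_iz_i$. The form
$$F(z)=\ell(z)^{d-1}\sum g_iz_i-\frac{d-1}{d}\Big(\sum g_ix_i\Big)\ell(z)^d$$
has gradient $g$ at $x$, and its coefficients are at most $\Lambda|g|$. Thus $\operatorname{Disc}(G-F)=0$. The bound on the coefficients of $\operatorname{Disc}$ gives $|\operatorname{Disc}(G)|\le\Lambda|g|$. Hence $|\nabla G|\ge\Lambda^{-1}$ on the unit sphere.

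Next we construct a tube of controlled size. On $K=\{|x|=1,\ G(x)=0\}$ put
$$w(x)=\overline{\nabla G(x)}\big/|\nabla G(x)|^2 .$$
Both $w$ and its derivative are bounded by $\Lambda$, and $G(x+zw(x))=z+O(\Lambda|z|^2)$ for $|z|\le1$. We can therefore choose $\varepsilon\ge\Lambda^{-1}$ so that
$$|G(x+zw(x))|\ge|z|/2\qquad\text{for }|z|\le\varepsilon .$$
The map $\Psi(x,z)=x+zw(x)$ on $K\times\{|z|=\varepsilon\}$ satisfies $\Psi(\lambda x,\lambda^dz)=\lambda\Psi(x,z)$ for $|\lambda|=1$. So it descends to a map from a circle bundle over $X_G$ into $U_G$. Shrinking $\varepsilon$ shows that this map induces the tube map on homology.

Let $\alpha=x^a\Omega/G^k$. Integrating $\Psi^*\alpha$ along the circles gives a closed form on $X_G$ that represents $\pm2\pi i\operatorname{Res}\alpha$. By the bounds above, its pointwise norm is at most $\Lambda$. The volume of $X_G$ is $d\operatorname{vol}(\mathbf P^{n-1})$, and harmonic forms minimize the $L^2$-norm in their class. Hence $\|\operatorname{Res}\alpha\|\le\Lambda$, which proves (a).

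(b) The number $\operatorname{Disc}(G)$ is a nonzero element of $\mathbb Q(i)$ of size $L^{O(1)}$. So the proof of (a) applies.

Choose the basis $e_1,\dots,e_b$ in (G2) using monomials $P$. Writing $P/G^j=PG^{k-j}/G^k$, we get
$$\|e_\mu\|\le\Lambda,\qquad|\langle e_\mu,\gamma\rangle|\le\Lambda|y_G(\gamma)|.$$
By (G3), the cup product matrix of this basis is block anti-triangular. The values of $\operatorname{res}$ on monomials solve a linear system of size $L^{O(1)}$. Up to a power of $2\pi i$, the determinant of the cup product matrix is therefore a nonzero element of $\mathbb Q(i)$ of size $L^{O(1)}$. Its absolute value is at least $\Lambda^{-1}$.

In an orthonormal basis, the cup product matrix has determinant of absolute value one. So the matrix expressing the $e_\mu$ in such a basis has entries at most $\Lambda$ and determinant at least $\Lambda^{-1}$ in absolute value. By Cramer's rule, its inverse has norm at most $\Lambda$. This proves (b). ∎

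**Corollary 2.3.** *Let $G$ be as in (b). Let $\gamma_1,\dots,\gamma_b$ be a $\mathbb Z$-basis of $H_n(U_G,\mathbb Z)$ with $\|\gamma_\mu\|\le2^L$. Then*
$$|a|\le\Lambda\,\Big|\sum a_\mu y_G(\gamma_\mu)\Big|\qquad\text{for all }a\in\mathbb C^b.$$

*Proof.* By (G2), each $\gamma_\mu$ corresponds to the primitive projection of an integral class on $X_G$. The intersection numbers of such projections lie in $\frac1d\mathbb Z$. The Gram determinant of the Hodge norm is the absolute value of the determinant of the intersection form, so it is at least $d^{-b}$. Now apply Cramer's rule and Proposition 2.2(b). ∎

## 3. Transport of period integrals

### 3.1 Admissible paths

**Definition 3.1.** A segment $[G_0,G_1]\subset\mathcal U$ is *$L$-admissible* if its endpoints are defined over $\mathbb Q(i)$ with size at most $L$, and all zeros of
$$\delta(u)=\operatorname{Disc}\big((1-u)G_0+uG_1\big)$$
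are at distance at least $2^{-L}$ from $[0,1]$. An *$L$-admissible path* consists of at most $L$ such segments.

**Lemma 3.2.** *For an $L$-admissible path, the following hold.*

*(a) Parallel transport between any two of its points changes Hodge norms by a factor of at most $\Lambda$.*

*(b) In time $L^{O(1)}$, the path can be cut into $L^{O(1)}$ steps $[G,G+H]$ of size $L^{O(1)}$, such that every flat section satisfies*
$$|y_{G+tH}(\gamma_t)|\le\Lambda\|\gamma_0\|_G\qquad(|t|\le2). \tag{3.1}$$

*Proof.* It suffices to treat one segment. Let $\varrho(u)$ be the minimum of $1$ and the distance from $u$ to the zeros of $\delta$. Each zero $z$ satisfies $\int_0^1du/|u-z|\le4L$. Therefore
$$\int_0^1\frac{du}{\varrho(u)}\le1+4DL. \tag{3.2}$$
Part (a) follows from Proposition 2.1.

For (b), approximate the zeros of $\delta$. From a point $u$, advance by a power of two between $\varrho(u)/16$ and $\varrho(u)/4$, shortening the last step if necessary. Since $\varrho$ is $1$-Lipschitz, each step but the last contributes at least $1/20$ to (3.2). So there are $O(DL)$ steps.

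For each step, $G+tH\in\mathcal U$ when $|t|<4$. When $|t|\le2$, the corresponding parameter $u$ is at distance at least $2^{-L-1}$ from the zeros of $\delta$. The leading coefficient of $\delta$ has size $L^{O(1)}$, so $|\operatorname{Disc}(G+tH)|\ge\Lambda^{-1}$. Propositions 2.1 and 2.2(a) now give (3.1). ∎

We produce admissible paths on a complex line as follows.

**Lemma 3.3.** *Suppose given a nonzero $\delta\in\mathbb Q(i)[t]$ of degree at most $L$, a closed axis-parallel square $Q$, and one or two marked points of $Q$, all of size at most $L$. Assume that $\partial Q$ and the marked points are at distance at least $2^{-L}$ from the zeros of $\delta$.*

*In time $L^{O(1)}$ one can construct a connected graph of segments in $Q$ such that:*

*(a) it contains the marked points and stays at distance at least $\Lambda^{-1}$ from the zeros;*

*(b) its loops generate the fundamental group of $Q$ minus the zeros.*

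*Proof.* Choose $\sigma$ with $\Lambda^{-1}\le\sigma\le2^{-L}$, smaller than the distance between any two distinct zeros. Around each zero in $Q$, and around each marked point, draw two vertical and two horizontal dyadic lines. Put one line on each side, at distance between $\sigma/8$ and $\sigma/4$ from the point. There is room to keep every line at distance at least $\sigma/(100L)$ from all zeros.

Take the parts of these lines inside $Q$, together with $\partial Q$. Each cell of this grid contains at most one zero, and a cell containing a marked point contains none. Join each marked point to the boundary of its cell. The resulting graph has the required properties. ∎

### 3.2 The deformation series

The following recursion is Griffiths–Dwork reduction at a fixed hypersurface, as in the algorithm of [PP]. It requires no Calabi–Yau hypothesis and no basis of cohomology along the family.

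**Lemma 3.4.** *Let $G\in\mathcal U$ and $H\in S_d$ have size at most $L$. For a flat section, write $y_{G+tH}(\gamma_t)=\sum_jy_jt^j$. For $M\ge2$, one can compute exactly a matrix $T_M$ over $\mathbb Q(i)$, independent of $\gamma$, such that*
$$T_My_0=\sum_{j<M}y_j .$$
*The cost is $L^{O(1)}M(\log_2M)^{O(1)}$.*

*Proof.* Regard $y(t)=y_{G+tH}(\gamma_t)$ as a functional on $S_{kd-n-1}$. Let $z(t)$ be the corresponding functional for pole order $k+1$.

The degree $(k+1)d-n-1$ exceeds the socle degree of $S/J$. So linear algebra writes each monomial $m$ of this degree as $m=\sum_iA_{m,i}\,\partial_iG$. Differentiation under the integral, and (2.1) applied to $G+tH$, give
$$y'(t)(P)=-k\,z(t)(HP),$$
$$z(t)(m)=\frac1k\,y(t)\Big(\sum_i\partial_iA_{m,i}\Big)-t\,z(t)\Big(\sum_iA_{m,i}\,\partial_iH\Big).$$
Thus $y'=\mathbf Az$ and $z=\mathbf By+t\,\mathbf Cz$, with constant matrices of size $L^{O(1)}$. On Taylor coefficients, with $z_{-1}=0$, this reads
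$$z_j=\mathbf By_j+\mathbf Cz_{j-1},\qquad y_{j+1}=\frac{\mathbf Az_j}{j+1}.$$
Put $s_j=\sum_{l<j}y_l$. The passage from $(y_j,z_{j-1},s_j)$ to $(y_{j+1},z_j,s_{j+1})$ is a matrix of order at most $3R$. Its entries, and a common denominator for them, have $L^{O(1)}+O(\log M)$ bits. Multiplying these $M$ matrices along a balanced binary tree, with fast integer multiplication, has the stated cost. ∎

**Proposition 3.5.** *There is an absolute constant $c$ with the following property. Consider an $L$-admissible path from $G_0$ to $G_1$, and a class $\gamma$ with $\|\gamma\|_{G_0}\le2^L$. From $p+L^c$ bits of $y_{G_0}(\gamma)$ after the binary point, one can compute the period vector of the transported class with error at most $2^{-p}$. The cost is $L^{O(1)}p(\log_2p)^{O(1)}$.*

*Proof.* Put $M=p+L^c$, and subdivide the path as in Lemma 3.2. By (G1), the orthogonal projection onto $E_G$ at each vertex is a computable matrix over $\mathbb Q(i)$ of size $L^{O(1)}$.

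First project the input onto $E_{G_0}$. At each step $[G,G+H]$, apply $T_M$, round to $M$ bits after the binary point, and project onto $E_{G+H}$. The rounding keeps all sizes at most $M+L^{O(1)}$. The projection ensures that every stored vector is exactly the period vector of some complex class.

Suppose the stored vector at $G$ is $y_G(\eta)$. By (3.1) and Cauchy's inequality, its Taylor coefficients satisfy $|y_j|\le\Lambda2^{-j}\|\eta\|$. Proposition 2.2(b) then shows that the next stored class differs from the transport of $\eta$ by at most
$$\Lambda2^{-M}(1+\|\eta\|)$$
in Hodge norm.

By Lemma 3.2(a), the rest of the path enlarges each such error by a factor of at most $\Lambda$. There are $L^{O(1)}$ steps. For $c$ large, induction shows that all stored classes have norm at most $\Lambda$, and that the final error is at most $\Lambda2^{-M}$. Here $\Lambda$ does not depend on $c$. Proposition 2.2(a) finishes the proof. ∎

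**Corollary 3.6.** *Suppose given an $L$-admissible loop, and a $\mathbb Z$-basis at its base point with Hodge norms at most $2^L$. From $L^{O(1)}$ bits of the period vectors of this basis, the monodromy matrix can be computed exactly in time $L^{O(1)}$.*

*Proof.* Let $Y$ and $Y'$ be the matrices of period vectors before and after transport. Then $Y'=YT$ with $T$ integral. Both $Y$ and $Y'$ have norm at most $\Lambda$. By Corollary 2.3, the least singular value of $Y$ is at least $\Lambda^{-1}$. So $L^{O(1)}$ bits determine $T=(Y^*Y)^{-1}Y^*Y'$ to within $1/3$ in each entry. Round to the nearest integers. ∎

### 3.3 The Fermat hypersurface

For $\zeta\in\mu_d^{n+1}/\mu_d$, consider the simplex
$$\sigma_\zeta=\{[\zeta_0u_0:\dots:\zeta_nu_n]: u_i\ge0\}\subset U_B .$$
By Pham [Ph], the affine variety $\{B=1\}$ retracts equivariantly onto the join of $n+1$ copies of $\mu_d$. Dividing by the diagonal $\mu_d$, we see that $U_B$ retracts onto the union of the $\sigma_\zeta$.

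This is a cell complex of dimension $n$ with at most $(d+1)^{n+1}$ cells. So $H_n(U_B,\mathbb Z)$ is the kernel of an explicit integer matrix, and a basis of size $R^{O(1)}$ can be computed in time $R^{O(1)}$. With the standard orientation, Dirichlet's integral gives
$$\int_{\sigma_\zeta}\frac{x^a\Omega}{B^k}=\frac{1}{d^n(k-1)!}\prod_{i=0}^n\zeta_i^{a_i+1}\,\Gamma\Big(\frac{a_i+1}{d}\Big).$$
These values can be computed to $p$ bits in time $R^{O(1)}p(\log_2p)^{O(1)}$, by binary splitting of the incomplete gamma series [BZ]. By Proposition 2.2(b), the basis has Hodge norms at most $2^{R^{O(1)}}$.

**Proposition 3.7.** *Let $G_*\in\mathcal U$ have size at most $L$. There is a $\mathbb Z$-basis of $H_n(U_{G_*},\mathbb Z)$ with Hodge norms at most $\Lambda$, whose period vectors can be computed to $p$ bits in time $L^{O(1)}p(\log_2p)^{O(1)}$.*

*Proof.* The polynomial $\operatorname{Disc}((1-t)B+tG_*)$ does not vanish at $0$ or $1$. Its zeros are therefore at distance at least $\Lambda^{-1}$ from both points. They also have absolute value at most $\Lambda$. Lemma 3.3, applied to a large square, gives an $L^{O(1)}$-admissible path from $B$ to $G_*$. Transport the Fermat basis along it, using Lemma 3.2(a) and Proposition 3.5. ∎

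This proves Theorem 1.1 when $X_G$ is smooth.

## 4. Period integrals of singular hypersurfaces

### 4.1 Cycles and local monodromy

Here we prove Theorem 1.2.

*The map is injective, with saturated image.* The function
$$\varphi_G=-\log\big(|G(x)|/|x|^d\big)$$
is a strictly plurisubharmonic exhaustion of $U_G$. It has finitely many critical values, because $e^{-2\varphi_G}$ is real algebraic. Choose $C$ above all of them. Then $K_G=\{\varphi_G\le C\}$ is a compact deformation retract of $U_G$.

For $G'$ close to $G$, the set $K_{G'}=\{\varphi_{G'}\le C\}$ is isotopic to $K_G$ inside $U_{G'}$. Morse theory for plurisubharmonic functions [Vo, Ch. 1] builds $U_{G'}$ from $K_{G'}$ by attaching cells of dimension at most $n$. Hence $H_{n+1}(U_{G'},K_{G'})=0$, and $H_n(U_{G'},K_{G'})$ is free. So $H_n(U_G,\mathbb Z)\to H_n(U_{G'},\mathbb Z)$ is injective with torsion-free cokernel. It remains to prove surjectivity onto the flat sections over $\mathbb C$.

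*The case of one node.* Here $X_G$ is homotopy equivalent to a nearby smooth hypersurface with one $n$-cell attached. Lefschetz duality gives $H_n(U_G)=H^n(\mathbf P^n,X_G)$. The sequence of this pair shows that $\dim H_n(U_G,\mathbb C)\ge b-1$.

The vanishing cycles are conjugate up to sign, and they span the primitive homology [Vo, Chs. 2–3]. This space is nonzero because $d\ge3$. So the Picard–Lefschetz transformation is not the identity, and its invariants have dimension at most $b-1$. This proves surjectivity in the nodal case.

*The general case.* Let $\gamma$ be a flat section of $\mathbb V_{\mathbb C}$ over $\mathcal B\cap\mathcal U$. For all $j\ge1$ and $P\in S_{jd-n-1}$, the functions
$$\Pi_j(P;G')=\int_\gamma\frac{P\,\Omega}{G'^{\,j}}$$
are holomorphic on $\mathcal B\cap\mathcal U$. By the nodal case, they extend across the general points of the discriminant. The remaining set has codimension at least two, so they extend to $\mathcal B$ by Hartogs' theorem.

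By continuity, their values at $G$ respect the relations (2.1) and satisfy $\Pi_{j+1}(PG;G)=\Pi_j(P;G)$. They therefore define a functional on $H^n(U_G,\mathbb C)$, that is, a class $\gamma_0\in H_n(U_G,\mathbb C)$.

Subtract from $\gamma$ the section defined by $\gamma_0$. Now all the $\Pi_j(P;\cdot)$ vanish at $G$. The derivative of $\Pi_j(P;\cdot)$ in a direction $H$ is $-j\,\Pi_{j+1}(HP;\cdot)$. So they vanish to infinite order at $G$, and hence identically. By (G1), the remaining section is zero. ∎

### 4.2 Reduction to one explicit line

Theorem 1.2 does not say how small the ball must be. The next proposition replaces smallness by conditions that can be checked.

**Proposition 4.1.** *Let $\mathcal B$ be a ball centred at $G\ne0$, and let $Q\subset\mathbb C$ be a closed square centred at $0$. Assume that:*

*(i) $\operatorname{Disc}(G+tB)\ne0$ for $t\in Q-\{0\}$;*

*(ii) $\operatorname{Disc}(G'+tB)\ne0$ for $G'\in\mathcal B$ and $t\in\partial Q$.*

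*Put $\mathcal D=\{(G',t)\in\mathcal B\times Q:G'+tB\in\mathcal U\}$, and pull $\mathbb V$ back to $\mathcal D$. Let $G'\in\mathcal B$ be such that $\operatorname{Disc}(G'+tB)$ has simple zeros, and let $\mathcal D_{G'}$ be the fibre over it. Then*
$$H_n(U_G,\mathbb Z)\cong\Gamma(\mathcal D,\mathbb V)\cong\Gamma(\mathcal D_{G'},\mathbb V).$$
*The first map extends that of Theorem 1.2, and the second is restriction.*

*Proof.* The second isomorphism is Zariski's argument. By (ii), the number of zeros in $Q$, counted with multiplicity, is constant on $\mathcal B$. Off the proper analytic subset where $\operatorname{Disc}(G'+tB)$ has a multiple zero, $\mathcal D\to\mathcal B$ is a fibre bundle. A point of $\partial Q$ gives a section of this bundle.

The fundamental group of the bundle surjects onto $\pi_1(\mathcal D)$. It is generated by the fibre and the section. The section extends over the contractible ball $\mathcal B$, so it contributes nothing to $\pi_1(\mathcal D)$. Hence $\pi_1(\mathcal D_{G'})\to\pi_1(\mathcal D)$ is onto, and restriction is an isomorphism.

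Now shrink $Q$, and then $\mathcal B$, keeping (i) and (ii). The number of zeros in the square does not change. So a general fibre of the smaller region is a deformation retract of the corresponding fibre of $\mathcal D$. By what we have just proved, $\Gamma(\mathcal D,\mathbb V)$ does not change.

When the region is small, every class in $H_n(U_G,\mathbb Z)$ defines a section on it. Conversely, Theorem 1.2 shows that any section agrees with such a class on $(\mathcal B\cap\mathcal U)\times\{0\}$. It then agrees everywhere, since $\mathcal D$ is connected. ∎

To find $G'$ deterministically, we need an explicit Lefschetz pencil through $B$.

**Lemma 4.2.** *In time $R^{O(1)}$ one can find an integer form $A\in S_d$ such that $\operatorname{Disc}(A+tB)$ has $D$ distinct zeros.*

*Proof.* Put $C=nd+1$ and
$$A_s=\sum_{i=0}^ni\,x_i^d+s\sum_{i\ne j}C^jx_i^{d-1}x_j .$$
Fix $i$. Substitute $s=u^{d-1}$, $t=-i+u^d\tau$, $x_i=1$, and $x_j=uv_j$ for $j\ne i$. Since $d\ge3$,
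$$u^{-d}(A_s+tB)=\tau+\phi(v)+O(u),\qquad\phi(v)=\sum_{j\ne i}\big((j-i)v_j^d+C^jv_j\big).$$
The function $\phi$ has $(d-1)^n$ critical points, all nondegenerate. Its critical values are the sums $\sum_{j\ne i}\kappa_j\zeta_j$, where $\zeta_j\in\mu_{d-1}$ and
$$|\kappa_j|=\Big(1-\frac1d\Big)C^j\Big(\frac{C^j}{d\,|j-i|}\Big)^{1/(d-1)}.$$
For each $j$, the sum of the $|\kappa_l|$ with $l<j$ is at most $n|\kappa_j|/(C-1)=|\kappa_j|/d$. Distinct elements of $\mu_{d-1}$ are at distance at least $4/(d-1)$. Looking at the largest index where two tuples $(\zeta_j)$ differ, we see that the critical values are distinct.

For small $u\ne0$, the implicit function theorem therefore gives $(d-1)^n$ distinct zeros of $\operatorname{Disc}(A_s+tB)$ near $t=-i$. Letting $i$ vary gives $D$ distinct zeros.

So the discriminant of $\operatorname{Disc}(A_s+tB)$ with respect to $t$ is a nonzero polynomial in $s$. Its degree is at most $2D^2$. Try $s=0,1,\dots,2D^2$. ∎

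### 4.3 The algorithm

Here we prove Theorem 1.1. Put $L=R+h$, and call a path *admissible* if it is $L^{O(1)}$-admissible.

**Step 1: a nearby smooth hypersurface.** The integer polynomial $\operatorname{Disc}(G+tB)$ has degree $D$, since $\operatorname{Disc}(B)\ne0$. Choose a power of two $\rho$, with $\Lambda^{-1}\le\rho\le1/8$, such that all its nonzero roots have absolute value at least $8\rho$.

Put $G_*=G+\rho B$. Proposition 3.7 provides a basis of $H_n(U_{G_*},\mathbb Z)$ with norms at most $\Lambda$, together with its period vectors.

**Step 2: a nearby line.** On the annulus $\rho/2\le|t|\le4\rho$ we have
$$|\operatorname{Disc}(G+tB)|\ge(\rho/2)^D .$$
The coefficient bound for $\operatorname{Disc}$ gives an explicit ball $\mathcal B$ about $G$, of radius at least $\Lambda^{-1}$, such that $\operatorname{Disc}(G'+tB)$ has no zero in this annulus for any $G'\in\mathcal B$. The square $Q=\{|\operatorname{Re}t|,|\operatorname{Im}t|\le\rho\}$ then satisfies (i) and (ii) of Proposition 4.1.

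Take $A$ from Lemma 4.2. By homogeneity, $\operatorname{Disc}(G+\varepsilon A+tB)$ has simple zeros for large $\varepsilon$. Hence it has simple zeros for all but at most $2D^2$ values of $\varepsilon$. By trial, find such a dyadic $\varepsilon$, of size $L^{O(1)}$, with $G+u\varepsilon A\in\mathcal B$ for $|u|\le2$. Put $G'=G+\varepsilon A$.

**Step 3: the surviving cycles.** The segment from $G_*$ to $G'+\rho B$ is admissible. Apply Lemma 3.3 to $\operatorname{Disc}(G'+tB)$, the square $Q$ and the point $\rho$. A spanning tree of the graph gives $L^{O(1)}$ admissible loops generating $\pi_1(\mathcal D_{G'})$. Base them at $G_*$ using the segment, and compute their integer monodromy matrices $T_\nu$ by Corollary 3.6.

By Proposition 4.1,
$$H_n(U_G,\mathbb Z)\cong\bigcap_\nu\ker(T_\nu-I)\subset\mathbb Z^b .$$
A Hermite normal form gives the rank $\beta$ and a basis $\gamma_1,\dots,\gamma_\beta$ of size $L^{O(1)}$. In particular $\|\gamma_\mu\|_{G_*}\le\Lambda$. None of these choices depends on $p$.

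**Step 4: evaluation at $G$.** Let $\gamma$ be one of the $\gamma_\mu$. Let $y(s)=\sum y_js^j$ be its period vector along $G_*-s\rho B$. In the disc $|s|<7$, the only possible singular member is at $s=1$, where the form is $G$.

Near $s=1$ the class is represented by a fixed compact cycle in $U_G$. Hence $y(s)$ is holomorphic on the whole disc, and $y(1)=y_G(\gamma)$.

We can reach any point of the circle $|s|=2$ by going from $0$ to $-2$ and then along the circle. This path stays at distance at least $1$ from the singular members. Propositions 2.1 and 2.2(a) give $|y(s)|\le\Lambda$ on the circle. Therefore
$$|y_j|\le\Lambda2^{-j},\qquad|y(1)|\le\Lambda. \tag{4.1}$$

An approximate initial vector need not come from $U_G$, so its series may diverge at $s=1$. We control the truncated series instead. For an arbitrary class $\eta$ at $G_*$, the same two propositions apply on $|s|\le1/2$. They bound its $j$-th Taylor coefficient by
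$$\Lambda2^j\|\eta\|. \tag{4.2}$$

Put $M=p+L^c$. Compute $y_{G_*}(\gamma)$ to $2M$ bits, project it onto $E_{G_*}$, and apply the matrix $T_M$ of Lemma 3.4 with $H=-\rho B$. By Proposition 2.2(b), the initial error is the period vector of a class of norm at most $\Lambda2^{-2M}$. By (4.1) and (4.2), the total error is at most
$$\Lambda\big(2^{-M}+2^M2^{-2M}\big).$$
This is at most $2^{-p}$ for a suitable absolute constant $c$.

Steps 1–3 cost $L^{O(1)}$. By Proposition 3.7 and Lemma 3.4, Step 4 costs $L^{O(1)}p(\log_2p)^{O(1)}$. The bound on the length of the period vectors is in (4.1). ∎

### 4.4 Monodromy of arbitrary pencils

Here we prove Theorem 1.3. Take $k=n$ and $L=R+h$. Put $G_s=G+sH$, and write
$$\operatorname{Disc}(G_s+tB)=t^mq(s,t),\qquad q(s,0)\not\equiv0 .$$
The polynomial $q(s,0)$ has degree at most $D$. Let $Z$ be its zero set.

Let $s_0\notin Z$. Choose a small square $Q$ and a ball $\mathcal B$ about $G_{s_0}$ as in Proposition 4.1. For $s$ close to $s_0$, the same square and a small ball about $G_s$ also satisfy (i) and (ii). Choose a general $G'$ in both balls. Proposition 4.1 identifies both $H_n(U_{G_{s_0}},\mathbb Z)$ and $H_n(U_{G_s},\mathbb Z)$ with $\Gamma(\mathcal D_{G'},\mathbb V)$. These identifications are compatible with viewing a compact cycle of $U_{G_{s_0}}$ as a cycle of $U_{G_s}$. This proves (a).

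For (b), choose an integer base point $s_0\in[0,D]$ outside $Z$. Apply Lemma 3.3 to $q(s,0)$ and a large square containing $Z$ and $s_0$. On the resulting graph, $|q(s,0)|\ge\Lambda^{-1}$. Choose a power of two $\rho$, with $\Lambda^{-1}\le\rho\le1/8$, so that
$$|q(s,t)|\ge\tfrac12|q(s,0)|$$
for all $s$ on the graph and all $|t|\le8\rho$.

Along the graph we then have $|\operatorname{Disc}(G_s+\rho B)|\ge\Lambda^{-1}$. So a spanning tree gives generating loops that are admissible for the smooth family $G_s+\rho B$.

Run Steps 1–3 at $G_{s_0}$ with this $\rho$. They determine $H_n(U_{G_{s_0}},\mathbb Z)$ as an explicit sublattice of $H_n(U_{G_{s_0}+\rho B},\mathbb Z)$. Compute the monodromy of the smooth family by Corollary 3.6. By the identification in (a), its restriction to this sublattice is the required monodromy. ∎
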